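\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\vG}{\check G}
\newcommand{\vB}{\check B}
\newcommand{\vT}{\check T}
\newcommand{\vM}{\check M}
\newcommand{\vg}{\check{\mathfrak g}}
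\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cl}{\mathrm{cl}}

\begin{document}

\title{On relative Langlands duality over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu and Wang found that Alvis-Curtis duality exchanges the Gan-Gross-Prasad branching law and the theta correspondence for unipotent representations of finite unitary groups. We establish a general duality of this kind. For a hyperspherical cotangent bundle $T^*X$ with a hyperspherical S-dual, we prove the conjecture of Finkelberg, Ginzburg and Travkin, and express unipotent multiplicities in $\C[X(\Fq)]$ through the dual variety. The local conjecture of Ben-Zvi, Sakellaridis and Venkatesh is not assumed.
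\end{abstract}

\maketitle

\section{Introduction}

The restriction problems of W. T. Gan, B. Gross and D. Prasad \cite{GGP} make sense over a finite field. For unipotent representations of finite unitary groups they were solved by D. Liu and Z. Wang \cite{LW}, and Wang \cite{W1} went on to arbitrary representations of classical groups. Comparing their answer with the theta correspondence computed by A.-M. Aubert, J. Michel and R. Rouquier \cite{AMR}, Liu and Wang noticed that Alvis-Curtis duality turns one into the other.

In the relative Langlands program of D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh \cite{BZSV}, these two models come from dual hyperspherical varieties. Further instances of this duality over finite fields were found in \cite{W2, SW}. On the geometric side, M. Finkelberg, V. Ginzburg and R. Travkin \cite{FGT} attached a representation of the Weyl group to a hyperspherical variety, and conjectured that dual varieties give the same representation up to the sign character. This has been checked for families of examples in \cite{FGT} and by G. Kapon and G. Shtotland \cite{KS}. A. Braverman, Finkelberg and Travkin \cite{BFT2} derived it under several assumptions, which include the local conjecture of \cite{BZSV}, that is, a derived Satake equivalence for the whole category of sheaves on a loop space.

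We show that for cotangent bundles the conjecture of \cite{FGT} follows from the definition of the S-dual alone, and that it makes the phenomenon of \cite{LW} a general law. Let $G\supset B\supset T$ be a connected reductive group over $\C$, a Borel subgroup and a maximal torus, with Weyl group $W$ and dual groups $\vG\supset\vB\supset\vT$. Call a $G$-variety $X$ {\sl admissible} if
\begin{itemize}
\item $X$ is smooth, affine and spherical, and a general point of $X$ has connected stabilizer in $B$.
\end{itemize}
These are the conditions under which $T^*X$ is hyperspherical \cite[\S3.7]{BZSV}. For a Hamiltonian $G$-variety $M$, let $\Lambda(M)$ be the zero level of the moment map of $B$. When $\Lambda(M)$ is Lagrangian, put
\[
H(M):=H^{BM}_{\mathrm{top}}(\Lambda(M),\Q).
\]
This space has the irreducible components of $\Lambda(M)$ as a basis. It carries the Springer action of $W$, which we normalize so that $H(\mathrm{pt})$ is trivial. The components of $\Lambda(T^*X)$ are the closures of the conormal bundles of the $B$-orbits on $X$.

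To $X$ one attaches a graded $\C[\hbar]$-algebra $Q_\hbar$ with an action of $\vG$, the quantized Plancherel algebra, which is recalled in Section \ref{ssec3.1}. As in \cite[\S8]{BZSV} and \cite{N}, a hyperspherical $\vG$-variety $\vM$ is {\sl S-dual} to $T^*X$ if $Q_\hbar$ is a quantization of $\vM$. The variety $\vM$ may have a Whittaker twist and need not be polarized. We begin with the conjecture of \cite{FGT} for such a pair.

\begin{theorem}\label{1.1}
Let $X$ be admissible, and let $\vM$ be a hyperspherical $\vG$-variety which is S-dual to $T^*X$.

(i) The variety $\Lambda(\vM)$ is Lagrangian, and its irreducible components are in canonical bijection with the $B$-orbits on $X$.

(ii) As representations of $W$,
\[
H(\vM)\cong H(T^*X)\otimes\sgn .
\]
\end{theorem}

To pass to finite fields, let $\sigma$ be an automorphism of finite order of $(G,X)$ preserving $B$ and $T$. By transport of structure it acts on $\vM$ and on $H(\vM)$. Choose a model of $(G,B,T,X,\sigma)$ over a sufficiently large finitely generated ring $R\subset\C$. A homomorphism $R\to\Fq$ gives varieties over $\overline{\mathbb F}_q$, denoted by the same letters, and we let $F$ be their Frobenius map composed with $\sigma$. Write $R^G_{T_w,\theta}$ for the Deligne-Lusztig characters of $G^F$ \cite{DL}. If $\sigma=1$, write $\pi_E$ for the constituent of $\C[G^F/B^F]$ attached to an irreducible representation $E$ of $W$, and use a generator of $\Fq^\times$ to regard characters of $T^F$ as elements of $\vT$.

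\begin{theorem}\label{1.2}
Let $X$ and $\vM$ be as in Theorem \ref{1.1}.

(i) For every $w\in W$,
\[
\langle R^G_{T_w,1},\C[X^F]\rangle_{G^F}=\sgn(w)\,\tr\big(w\sigma,H(\vM)\big).
\]

(ii) If $\sigma=1$, the multiplicity of $\pi_E$ in $\C[X^F]$ equals that of $E\otimes\sgn$ in $H(\vM)$.

(iii) If $\sigma=1$ and $\theta$ is any character of $T^F$, then $\langle R^G_{T,\theta},\C[X^F]\rangle_{G^F}$ is the number of irreducible components of the fixed locus $\Lambda(\vM)^\theta$.
\end{theorem}

For products of general linear and unitary groups, unipotent characters are combinations of the $R^G_{T_w,1}$, so (i) determines the whole unipotent part of $\C[X^F]$. When both sides are cotangent bundles we get a duality between permutation representations.

\begin{corollary}\label{1.3}
Suppose in addition that $\sigma=1$ and $\vM=T^*\check X$ for an admissible $\vG$-variety $\check X$, also defined over $R$. Then
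\[
\langle R^G_{T_w,1},\C[X^F]\rangle=\sgn(w)\langle R^{\vG}_{\vT_w,1},\C[\check X^F]\rangle,
\qquad
\langle \pi_E,\C[X^F]\rangle=\langle \pi_{E\otimes\sgn},\C[\check X^F]\rangle .
\]
In type $A$, the unipotent parts of $\C[X^F]$ and $\C[\check X^F]$ are Alvis-Curtis dual to each other.
\end{corollary}

Thus in type $A$ there is a commutative square
\[
\xymatrix@C=7em{
T^*X\ar@{<->}[r]^{\text{S-duality}}\ar[d] & T^*\check X\ar[d]\\
\C[X^F]_{\mathrm{unip}}\ar@{<->}[r]^{\text{Alvis-Curtis}} & \C[\check X^F]_{\mathrm{unip}}.
}
\]
For example, $X=(\GL_n\times\GL_{n+1})/\GL_n$ has $\check X=\Hom(\C^n,\C^{n+1})$ by \cite{BFGT}, and $\C[\check X^F]$ is the Weil representation. The square is then the analogue for general linear groups of the diagram in \cite{LW}. With $\sigma$ an outer involution, Theorem \ref{1.2} (i) expresses the corank one multiplicities of \cite{LW} through the same dual variety. The orthogonal Gan-Gross-Prasad variety has a non-polarized S-dual \cite{BFT1}, and is covered by Theorems \ref{1.1} and \ref{1.2}.

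The proofs rest on a Koszul duality which holds for every admissible $X$, with no hypothesis on its dual. Put $Q=Q_\hbar/(\hbar-1)$. For an infinitesimal character $\lambda\in\Lie T$ of $\vG$, let $\cO_\lambda$ be the corresponding category $\cO$ of $Q$, defined in Section \ref{ssec3.1}.

\begin{theorem}\label{1.4}
Let $X$ be admissible and let $\lambda\in X_*(T)$ be regular. Then $\cO_\lambda$ is equivalent to the category of finite dimensional modules over
\[
\Ext^*_B\Big(\bigoplus_O\IC_O,\ \bigoplus_O\IC_O\Big)
\]
on which the elements of positive degree act nilpotently. Here $O$ runs over all $B$-orbits on $X$.
\end{theorem}

Here is the plan of the proof. Localizing to the fixed points of a twisted loop rotation describes $\cO_\lambda$ in terms of {\sl some} of the sheaves $\IC_O$. This use of localization is taken from \cite{BFT2} and from the work of B. Webster \cite{We} on Coulomb branches. Two further steps replace the assumptions of \cite{BFT2}. First, a Harder-Narasimhan recursion shows that every orbit occurs (Proposition \ref{gen}). Second, the simple objects of $\cO_\lambda$ are also described by twisted local systems on the components of $\Lambda(\vM)$, and a priori a component might carry none or several of them. By letting $\lambda$ vary over non-integral and transcendental values, we show that it carries exactly one (Proposition \ref{key}).

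Some remarks on the scope of these results are in order.
\begin{itemize}
\item It is conjectured in \cite{BZSV} that the S-dual of $T^*X$ is hyperspherical and is given by a combinatorial recipe. We do not prove this. In Theorem \ref{1.1}, as in the conjecture of \cite{FGT}, one starts from a dual pair.
\item The conclusion of Theorem \ref{1.1} (ii) is symmetric, but one member of the pair has to be an untwisted cotangent bundle.
\item Outside type $A$, Theorem \ref{1.2} gives the uniform projection and the principal series constituents of the unipotent part. It does not give the multiplicity of each remaining unipotent character.
\end{itemize}

Section \ref{sec2} treats Borel orbits and their relation to Deligne-Lusztig characters. Section \ref{sec3} contains the proof of Theorem \ref{1.4}. Section \ref{sec4} describes category $\cO$ for a quantized hyperspherical variety. The remaining results are proved in Section \ref{sec5}.

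\section{Borel orbits and Deligne-Lusztig characters}\label{sec2}

Throughout, $X$ is admissible and $\cB=G/B$. We identify $B$-orbits on $X$ with $G$-orbits on $X\times\cB$. For an orbit $O$, let $S_O\subset T$ be the image under $B\to T$ of the stabilizer of a point of $O$. For a simple reflection $s$, the {\sl $s$-line} through a point of $X\times\cB$ is its fiber under the projection to $X\times G/P_s$.

\subsection{The Hecke module}
The following facts are essentially contained in \cite{Kn}.

\begin{lemma}\label{orb}
(i) All stabilizers of $B$ on $X$ are connected. In particular $S_O$ is a torus.

(ii) If $S_O=1$ and $O$ is not open in $X$, then for some $s$ the $s$-line through a point of $O$ is the union of that point and an affine line lying in an orbit $O'$ of larger dimension, with $S_{O'}=1$.

(iii) Let $A\subset T$ be a closed subgroup. Every connected component of $X^A$ is admissible for $Z_G(A)^\circ$. The map $O\mapsto O^A$ is a bijection from the $B$-orbits with $A\subset S_O$ to the $B^A$-orbits on $X^A$.
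\end{lemma}

\begin{proof}
Let $X'$ be the closure of a $G$-orbit and $\Gamma(X')$ the monoid of weights of $B$-eigenfunctions on $X'$. The group $\Z\Gamma(X')$ is the annihilator of the stabilizer of a general point of $X'$. Since $X$ is normal, $\Gamma(X)$ is saturated in $\Z\Gamma(X)$, and $\Gamma(X')$ is a face of it. So $\Z\Gamma(X')$ is a direct summand of $\Z\Gamma(X)$, of smaller rank if $X'\ne X$. Hence the open $B$-orbit $O$ of $X'$ has connected stabilizers, and $S_O\neq1$ if $X'\neq X$.

Let $y$ lie in a $B$-orbit which is not open in its $G$-orbit. For some $s$, the stabilizer $J$ of the $s$-line through $y$ has a dense orbit on this line which misses $y$. By descending induction on dimension, the points of this dense orbit have connected stabilizers. Thus $J$ is connected, and it is the stabilizer of $y$. This gives (i). If $S_O=1$ then $J$ is unipotent, which gives (ii).

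Let $N$ be the unipotent radical of $B$. For a suitable $x\in O$ we have $B_x=S_O\ltimes N_x$ and $O=T\times^{S_O}(N/N_x)$. So $O^A$ is empty unless $A\subset S_O$, in which case it equals $T\times^{S_O}(N^A/N_x^A)$. This gives (iii).
\end{proof}

By (i), the orbits cut an $s$-line into $\mathbb P^1$, into $\mathrm{pt}\sqcup\mathbb A^1$, or into $\mathrm{pt}\sqcup\mathrm{pt}\sqcup\Gm$. Counting the points of these pieces as polynomials in $q$ makes the $\Z[q]$-valued functions on the set of orbits a module over the Hecke algebra of $W$ \cite{LV, Kn, MS}. Its specialization at $q=1$ is a representation of $W$ on the space $\cK(X)$ of $\Q$-valued $G$-invariant functions on $X\times\cB$. Explicitly, $(sf)(y)$ is the integral of $f$, with respect to the Euler characteristic, over the $s$-line through $y$ with $y$ removed.

Characteristic cycles commute with convolution on the flag variety \cite{KT}, so they give an isomorphism of $W$-modules (see also \cite{KS})
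\begin{equation}\label{KH}
\cK(X)\cong H(T^*X).
\end{equation}

\subsection{Multiplicities of Deligne-Lusztig characters}
We take $R$ so large that reduction to $\overline{\mathbb F}_q$ preserves the set of orbits, the connectedness of their stabilizers, the tori $S_O$ and the decompositions of the lines, and so that each orbit is defined over $R$. The next formula is an instance of Shintani descent \cite{DM}. Related formulas are in \cite{L1, R}.

\begin{proposition}\label{DL}
For $w\in W$ we have $\langle R^G_{T_w,1},\C[X^F]\rangle_{G^F}=\tr(w\sigma,\cK(X))$.
\end{proposition}

\begin{proof}
Let $m>0$ be a multiple of the order of $\sigma$. By Lang's theorem, the $G^{F^m}$-invariant functions on $(X\times\cB)^{F^m}$ form the Hecke module with parameter $q^m$, and $F$ acts on them by $\sigma$. The trace of $T_wF$ on this space is therefore $p(q^m)$, where $p$ is a polynomial with $p(1)=\tr(w\sigma,\cK(X))$. It is also
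\[
|G^{F^m}|^{-1}\,\#\{(g,x,b)\in (G\times X\times\cB)^{F^m}:\ gF(x)=x,\ (b,gF(b))\text{ in position }w\}.
\]
Write $g=h^{-1}F(h)$ and translate $(x,b)$ by $h$. We obtain a point of $X^F\times\cB_w$, where $\cB_w$ is the Deligne-Lusztig variety, on which $F^m$ acts as the element $F^m(h)h^{-1}$ of $G^F$. The trace formula gives
\[
p(q^m)=\sum_i(-1)^i\tr\Big(F^m,\big(\overline{\Q}_\ell[X^F]\otimes H^i_c(\cB_w)\big)^{G^F}\Big).
\]
Both sides are finite linear combinations of exponential functions of $m$. Hence the equality persists at $m=0$, where it is the assertion.
\end{proof}

\subsection{Attracting sets}
Let $\beta$ be a cocharacter of $G$, with parabolic subgroup $P_\beta$ and Levi subgroup $L_\beta$. A connected component $Y$ of $(X\times\cB)^\beta$ is the product of a component of $X^\beta$ and the flag variety of $L_\beta$. For an $L_\beta$-invariant function $f$ on $Y$, put $f^+(y)=f(\lim_{z\to0}\beta(z)y)$ if the limit exists and lies in $Y$, and $f^+(y)=0$ otherwise. Define $I_\beta(f)\in\cK(X)$ by
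\[
I_\beta(f)(y)=\int_{G/P_\beta}f^+(g^{-1}y)\,d\chi .
\]

\begin{proposition}\label{gen}
The functions $I_\beta(\one_Y)$, for all $\beta$ and $Y$, span $\cK(X)$.
\end{proposition}

\begin{proof}
Let $\cC$ be their span. It contains the constant function $I_0(\one)$. The attracting set of $Y$ is a product $Z\times D$, where $D$ is a $P_\beta$-orbit on $\cB$, and for fixed $Z$ all such orbits occur. Since $W$ acts on the $P_\beta$-invariant functions on $\cB$, the space $\cC$ is $W$-stable.

We argue by induction on the rank of $G$. If $\nu$ is a cocharacter of $L_\beta$, then $I_\beta\circ I_\nu=I_{n\beta+\nu}$ for $n\gg0$. By Lemma \ref{orb} (iii), the induction hypothesis applies to $L_\beta/\beta(\Gm)$ when $\beta\ne0$. It gives
\begin{equation}\label{ind}
I_\beta(f)\in\cC\quad\text{for all }\beta\neq0\text{ and all }f.
\end{equation}

We first show that $\one_O\in\cC$ if $S_O=1$. In Lemma \ref{orb} (ii) we have $s\one_O=\one_{O'}$, so we may assume that $O$ is open. Then $\Gamma(X)$ has full rank. Let $\phi$ be the product of eigenfunctions whose weights generate $\Gamma(X)$. Its weight is regular dominant, and its zero set is the complement of $O$. This weight defines an ample equivariant line bundle on $X\times\cB$. Since $\C[X]$ is multiplicity free, the invariant sections of the powers of this bundle are the scalar multiples of the powers of $\phi$. So the semistable locus is $O$.

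By the Kempf-Ness stratification (\cite{Ki}, and \cite[\S2.1]{HL} for varieties projective over an affine one), the unstable locus is a finite disjoint union of strata of the form $G\times^{P_\beta}(Y')^+$. Here $\beta\neq0$, the set $Y'$ is open and $L_\beta$-stable in a component of the fixed locus, and $(Y')^+$ is its attracting set. Therefore
\[
\one_O=\one-\sum I_\beta(\one_{Y'})\in\cC .
\]

Now suppose that $d=\dim S_O>0$. Choose $y\in O\subset X\times\cB$, a maximal torus $S$ of $G_y$ and a general cocharacter $\beta$ of $S$. Put $L=L_\beta=Z_G(S)$. The value of $I_\beta(\one_{Ly})$ at a point $y'$ is the Euler characteristic of
\[
\{gP_\beta:\ \lim_{z\to0}\beta(z)g^{-1}y'\in Ly\},
\]
and hence also that of the fixed locus in this set of a maximal torus $S'$ of $G_{y'}$. Assume that $\dim S'\ge d$. A fixed coset has a representative $g$ with $g^{-1}S'g\subset L$. The limit point is then fixed by the torus $S\cdot g^{-1}S'g$, while its stabilizer has rank $d$. So $g^{-1}S'g=S$ and $g^{-1}y'\in Ly$.

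Thus the value at $y'$ is zero unless $y'\in O$. For $y'=y$ and $S'=S$, the fixed locus is a nonempty subset of the finite set $N_G(S)/L$. It follows that $I_\beta(\one_{Ly})$ is a positive multiple of $\one_O$ plus a combination of functions $\one_{O'}$ with $\dim S_{O'}<d$. By \eqref{ind} and induction on $d$, we get $\one_O\in\cC$.
\end{proof}

\section{S-duals and localization}\label{sec3}

\subsection{The Plancherel algebra}\label{ssec3.1}
Put $\widehat G=G[[t]]\rtimes\Gm$, where $\Gm$ acts by loop rotation. For a representation $V$ of $\vG$, let $\IC_V$ be the corresponding perverse sheaf on the affine Grassmannian $\Gr$. Let $\cU_\hbar$ be the Rees algebra of $\cU=U(\vg)$. By \cite{BF}, the graded category of the $\IC_V$, with morphisms $\Ext^*_{\widehat G}$, is monoidally equivalent to the category of free Harish-Chandra bimodules $\cU_\hbar\otimes V$. Under this equivalence $H^*_{\widehat G}(\mathrm{pt})$ is the center of $\cU_\hbar$, by the Harish-Chandra isomorphism.

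Embed $X$ in a representation $\C^d$ of $G$. Let $X_n=X((t))\cap t^{-n}\C[[t]]^d$, and let $X_{n,m}$ be the closure of the image of $X_n$ modulo $t^m$. Equivariant constructible complexes on $X_n$, and their $\Ext$ groups, are defined as the direct limit over $m$ of those on the varieties $X_{n,m}$, under $*$-pullback. Letting $n$ grow, we get a category on which the $\IC_V$ act by convolution. It contains the constant sheaf $\delta$ on $X[[t]]$.

The quantized Plancherel algebra \cite[\S8]{BZSV} is the graded $\vG$-algebra $Q_\hbar$ characterized by isomorphisms
\begin{equation}\label{Q}
\Ext^*_{\widehat G}(\IC_V\star\delta,\IC_{V'}\star\delta)=\Hom_{Q_\hbar,\vG}(Q_\hbar\otimes V,Q_\hbar\otimes V'),
\end{equation}
compatible with composition and with the action of the representations of $\vG$. By \cite{BF} it has a quantum moment map $\cU_\hbar\to Q_\hbar$. For a vector space $X$ this construction is due to \cite{BFN}.

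To say that $\vM$ is S-dual to $T^*X$ means that $Q_\hbar$ is flat over $\C[\hbar]$ and that $Q_\hbar/\hbar\cong\C[\vM]$. The isomorphism must respect the $\vG$-actions, Poisson brackets and moment maps. It must also respect the gradings, where we allow the usual regrading by a central cocharacter of $\vG$.

A $\vG$-equivariant $Q$-module carries an action of $\cU$ which commutes with $Q$. It is the difference between the derivative of the action of $\vG$ and the action through the moment map. For $\lambda\in\Lie T=(\Lie\vT)^*$, let $\cO_\lambda$ be the category of finitely generated $\vG$-equivariant $Q$-modules on which this copy of $\cU$ has generalized infinitesimal character $\lambda$. Write $\pr_\lambda$ for the projection to this character.

\subsection{Localization}
Put $\widehat T=T\times\Gm$. We fix signs so that the infinitesimal character $\lambda$ corresponds to the point $(-\lambda,1)$ of $\Lie\widehat T$. Assume that $\lambda$ is regular, and put $e=\exp(2\pi i\lambda)\in T$. Let $A\subset\widehat T$ be the smallest torus whose Lie algebra contains $(-\lambda,1)$.

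The $A$-fixed points of $X((t))$ are the loops $t^\lambda x$ with $x\in X^e$. Those of $G[[t]]$ are the loops $t^\lambda bt^{-\lambda}$ with $b$ in a Borel subgroup $B_\lambda\supset T$ of $Z_G(e)^\circ$. By Lemma \ref{orb} (iii), the group $B_\lambda$ has connected stabilizers on $X^e$, and the number of its orbits is
\[
m(e):=\#\{O:\ e\in S_O\}.
\]

Fix a countable algebraically closed field $k_0\subset\C$, which may be enlarged later. For a subtorus $S\subset T$, call $\lambda$ {\sl $S$-generic} if $\lambda=\lambda_0+\eta$, where $\lambda_0\in X_*(T)$ is regular dominant, and $\eta\in\Lie S$ has coordinates algebraically independent over $k_0$ in a basis of $X_*(S)$. In this case $X^e=X^S$, the group $L=Z_G(e)=Z_G(S)$ is a Levi subgroup, and $B_\lambda=B\cap L$.

\begin{proposition}\label{loc}
Let $\lambda$ be regular. There is a set $\Omega$ of $B_\lambda$-orbits on $X^e$ such that $\cO_\lambda$ is equivalent to the category of finite dimensional modules over
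\[
\Ext^*_{B_\lambda}\Big(\bigoplus_{O\in\Omega}\IC_O,\ \bigoplus_{O\in\Omega}\IC_O\Big)
\]
on which the elements of positive degree act nilpotently. In particular, objects of $\cO_\lambda$ have finite length, and there are at most $m(e)$ simple ones. If $\lambda$ is $S$-generic for some $S$, then $\Omega$ consists of all the orbits.
\end{proposition}

\begin{proof}
Let $\mathfrak m\subset H^*_{\widehat G}(\mathrm{pt})$ and $\widehat{\mathfrak m}\subset H^*_{\widehat T}(\mathrm{pt})$ be the maximal ideals of $(-\lambda,1)$. The modules $Q\otimes V$ are projective generators of the category of equivariant $Q$-modules. So $\cO_\lambda$ is determined by the spaces \eqref{Q} at $\hbar=1$, taken modulo the powers of $\mathfrak m$. The groups $\Ext_{\widehat T}$ are obtained from $\Ext_{\widehat G}$ by extension of scalars, and this extension is \'etale at a regular point. We may therefore use $\Ext_{\widehat T}$ modulo the powers of $\widehat{\mathfrak m}$.

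On a $\widehat T$-variety, a complex whose restriction to the $A$-fixed locus vanishes is annihilated by an element outside $\widehat{\mathfrak m}$. This is the localization theorem. After localizing at $\widehat{\mathfrak m}$, it has two consequences:
\begin{enumerate}
\item[(a)] restriction to the fixed locus is fully faithful on $\Ext^*_{\widehat T}$;
\item[(b)] for a proper map $p$ with restriction $p^A$ to the fixed loci, the natural map from the restriction of $p_*\cF$ to $p^A_*$ of the restriction of $\cF$ is an isomorphism.
\end{enumerate}
For $n$ large, the varieties $X_{n,m}^A$ eventually form a decreasing sequence of closed subvarieties of $(\C^d)^e$ with intersection $X^e$. So they equal $X^e$ for $m$ large. Since localization commutes with direct limits, (a) and (b) hold on $X((t))$.

Let $\cT\to\Gr$ be a Bott-Samelson variety induced from the Iwahori subgroup to $G[[t]]$, and let $E_\cT$ be the direct image of its constant sheaf. Each $E_\cT$ is a sum of shifts of sheaves $\IC_V$, and each simple $\IC_V$ occurs in some $E_\cT$. So we may replace the objects $\IC_V\star\delta$ by the $E_\cT\star\delta$. The latter is the direct image of the constant sheaf on
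\[
\widetilde\cT=\{(\tau,y)\in\cT\times X((t)):\ y\in g_\tau X[[t]]\},
\]
where $g_\tau$ represents the image of $\tau$ in $\Gr$.

Every point of $\Gr^A$ is represented by a loop $t^\lambda gt^{-\mu}$, with $g\in Z_G(e)^\circ$ and $\mu\in\lambda+X_*(T)$. Over the component of $\Gr^A$ determined by $\mu$, the map $\widetilde\cT^A\to\cT^A$ is a bundle with fibers $gX_\mu^+$, where
\[
X_\mu^+=\{x\in X^e:\ t^\mu x\in X[[t]]\}.
\]
This variety is closed in $X^e$. It is smooth, being the fixed locus of a torus in a jet scheme of $X$ of high order. Hence $\widetilde\cT^A$ is smooth and proper over $X^e$.

By (b) and the decomposition theorem, $E_\cT\star\delta$ localizes to a sum of shifts of simple $B_\lambda$-equivariant perverse sheaves. As the stabilizers are connected, these are sheaves $\IC_O$. Let $\Omega$ be the set of orbits which occur. The torus $A$ acts trivially on $\widetilde\cT^A$ and on $X^e$, so at $\hbar=1$ the groups $\Ext_{\widehat T}$ between these direct images become $\Ext_T=\Ext_{B_\lambda}$, and $\widehat{\mathfrak m}$ becomes the augmentation ideal of $H_T^*(\mathrm{pt})$. The equivalence now follows from (a). The Ext algebra is finite over $H_T^*(\mathrm{pt})$ and nonnegatively graded, with $\C^\Omega$ in degree zero. So the simple objects are indexed by $\Omega$.

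Finally let $\lambda=\lambda_0+\eta$ be $S$-generic. The components of $\Gr^A$ are the varieties $L/P_{\mu_0}$, where $\mu=\mu_0+\eta$ and $\mu_0\in X_*(T)$ is dominant for $L$. Moreover $X^+_\mu$ is the attracting set of $\mu_0$ in $X^S$. A $B_\lambda$-orbit $D\subset L/P_{\mu_0}$ is a connected component of the $A$-fixed locus of a $G[[t]]$-orbit in $\Gr$. Choose $\cT$ with image the closure of this orbit. Then $D$ is open in the image of $\cT^A$, so a shift of $\IC_D$ is a summand of the direct image of the constant sheaf of $\cT^A$.

Hence, for every $D$ and every connected component $Z$ of $X_\mu^+$, all summands of $\IC_D\star\C_Z$ come from $\Omega$. As $D$ and $Z$ vary, the Euler characteristics of the stalks of these complexes span the same space of functions as the $I_{\mu_0}(\one_Y)$ for $(L,X^S)$. By Proposition \ref{gen}, all these functions together span $\cK(X^S)$. Therefore $\Omega$ contains every orbit.
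\end{proof}

Since $\cO_\lambda$ depends only on the $W$-orbit of $\lambda$, the case $S=1$ is Theorem \ref{1.4}.

\subsection{Tensor products}
Let $\lambda$ be $S$-generic. For a pure complex $\cF$ of weight zero on $X^S$, define a function
\[
\cl(\cF)(x)=\sum_{i,j}(-1)^{i+j}\dim\mathrm{gr}^W_jH^i(\cF_x).
\]
Normalize $\IC_O$ to be constant in degree zero on $O$. Then the $\cl(\IC_O)$ form a basis of $\cK(X^S)$, and the coordinates of $\cl(\cF)$ are the multiplicities of the $\IC_O$ in $\cF$, counted without regard to shifts. Weight polynomials are additive and take convolution to the action of the Hecke algebra, and $\cl$ is their value at $q^{1/2}=-1$. So $\cl$ takes convolution to the action of the Weyl group $W_L$.

By Proposition \ref{loc}, an object $\cM\in\cO_\lambda$ assigns a finite dimensional space $\cM(\IC_O)$ to each orbit. We get a perfect pairing
\begin{equation}\label{pair}
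K_0(\cO_\lambda)_\Q\times\cK(X^S)\to\Q,\qquad\langle\cM,\cl(\IC_O)\rangle=\dim\cM(\IC_O).
\end{equation}
Write $V(\nu)$ for the weight spaces of a representation $V$ of $\vG$.

\begin{proposition}\label{tensor}
Let $\lambda$ and $\lambda'$ be $S$-generic, with $\lambda'-\lambda\in X_*(T)$. For $\cM\in\cO_{\lambda'}$ and $f\in\cK(X^S)$,
\[
\langle\pr_\lambda(V^*\otimes\cM),f\rangle=\sum_{w\in W_L}\dim V(\lambda'-w\lambda)\,\langle\cM,wf\rangle .
\]
\end{proposition}

\begin{proof}
By linearity we may assume that $V$ is the representation corresponding to $E_\cT$, with the shifts forgotten. Apply (b), at the point $\lambda'$, to the map defining a convolution $E_\cT\star\cF$. It gives an isomorphism, natural in $\cF$,
\[
(E_\cT\star\cF)|_{t^{\lambda'}X^S}\cong\bigoplus_\mu K_\mu\star\big(\cF|_{t^\mu X^S}\big).
\]
Here $\mu$ runs over the $L$-dominant elements of $\lambda+X_*(T)$, and $K_\mu$ is the part of the direct image of the constant sheaf of $\cT^A$ which lies on the component of $\Gr^A$ indexed by $\mu$.

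The ring $H^*_{\widehat G}(\mathrm{pt})$, acting through $\cF$, has generalized character $\mu$ on the summand indexed by $\mu$. By genericity, the only such $\mu$ in $W\lambda$ is $\lambda$. Since tensoring with $V^*$ is adjoint to tensoring with $V$, we obtain
\[
\pr_\lambda(V^*\otimes\cM)(\IC_O)=\cM(K_\lambda\star\IC_O).
\]

It remains to compute $\cl(K_\lambda)$ on the flag variety of $L$. The varieties $\cT$ and $\cT^A$ are smooth and projective with finitely many $\widehat T$-fixed points, so they have even cohomology. Hence $E_\cT$ and $K_\lambda$, which are sums of shifted intersection complexes of Schubert varieties, have even stalks. The point $w$ of the flag variety of $L$ is the point $t^{\lambda'-w\lambda}$ of $\Gr$. The value of $\cl(K_\lambda)$ there is the Euler characteristic of the fiber of $\cT^A$, which equals that of the fiber of $\cT$. This is the total dimension of the stalk of $E_\cT$, namely $\dim V(\lambda'-w\lambda)$ by \cite{L2}.
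\end{proof}

\section{Quantized hyperspherical varieties}\label{sec4}

From now on $\vM$ is hyperspherical and S-dual to $T^*X$.

\subsection{Whittaker induction}
We use only the following description of $\vM$, given by the structure theorem \cite[Theorem 3.6.1]{BZSV}. There are an $\mathfrak{sl}_2$-triple in $\vg$, a reductive subgroup $K\subset\vG$ centralizing it, and a symplectic representation $\Sigma_0$ of $K$. Let $\vg=\bigoplus\vg_i$ be the grading defined by the triple, let $U$ have Lie algebra $\vg_{\geq1}$, and put
\[
P=KU,\qquad\Sigma=\Sigma_0\oplus\vg_1 .
\]
The group $K$ acts linearly on the symplectic space $\Sigma$, with quadratic moment map. The group $U$ acts by translations, and the moment map on $\vg_{\ge2}$ is the Whittaker character of the triple. Then $\vM$ is the Hamiltonian reduction of $T^*\vG\times\Sigma$ by $P$. It is a vector bundle over $\vG/K$. Its grading combines dilations with the cocharacter of the triple.

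Let $\cW$ be the Weyl algebra of $\Sigma$. For $c\in(\mathfrak k^*)^K$, give $\cW$ the symmetrized quantum moment map shifted by $c$. Let $Q_c$ be the quantum Hamiltonian reduction of $D(\vG)\otimes\cW$ by $P$. Its Rees algebra is a quantization of $\vM$.

\begin{lemma}\label{rigid}
For some $c$, the algebra $Q_\hbar$ is isomorphic to the Rees algebra of $Q_c$, compatibly with the gradings, the $\vG$-actions and the quantum moment maps.
\end{lemma}

\begin{proof}
This is the classification of quantizations by their periods \cite{BK, Lo}, in the equivariant form of \cite{RW}. We recall how it applies. Since $\vG\times\Gm$ is reductive, all choices below can be made equivariantly.

Suppose that the products of the two quantizations are identified modulo $\hbar^{k+1}$ and their moment maps modulo $\hbar^k$. This is possible for $k=1$, as $\vM$ is smooth and affine. The differences of the brackets and of the moment maps in the next order form an equivariantly closed $2$-form of weight $2-2k$. If it is the equivariant differential of a $1$-form, the corresponding vector field corrects the identification to the next order. The obstruction is thus a class in $H^2_{\vG}(\vM)$.

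This class vanishes for $k>1$, because $\Gm$ acts trivially on cohomology. For $k=1$, changing $c$ by $c'$ changes it by the image of $c'$ under the isomorphism
\[
(\mathfrak k^*)^K\cong H^2_K(\mathrm{pt})\cong H^2_{\vG}(\vM),
\]
by the Duistermaat-Heckman theorem (cf.\ \cite{Lo}). So for a suitable $c$ the $\hbar$-adic completions are isomorphic. In both algebras the grading of each $\vG$-isotypic component is bounded below. Hence each algebra is the $\vG\times\Gm$-finite part of its completion.
\end{proof}

Let $\check\cB$ be the flag variety of $\vG$, and let $D_\lambda$ be the sheaf of twisted differential operators on it with infinitesimal character $\lambda$. Equivariance is meant in the strong sense, that is, the derivative of the group action is given by the moment map. Call a regular $\lambda$ {\sl dominant} if no positive root of $G$ takes a negative integer value on it. Every $S$-generic $\lambda$ is dominant.

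\begin{lemma}\label{BB}
For $\lambda$ regular dominant, the full subcategory of $\cO_\lambda$ on which the center of $\cU$ acts by scalars is equivalent to the category of coherent $P$-equivariant $D_\lambda\otimes\cW$-modules on $\check\cB$.
\end{lemma}

\begin{proof}
By \cite{BB1}, global sections identify $P$-equivariant $D_\lambda\otimes\cW$-modules with $P$-equivariant $\cU\otimes\cW$-modules of infinitesimal character $\lambda$. On $P$-equivariant $\cU\otimes\cW$-modules, the functor of $U$-invariants is exact \cite[\S6]{GG}, hence so is the functor of $P$-invariants. Let $\Pi$ represent the latter. Exactness also gives $(\cM\otimes V)^U\cong\cM^U\otimes V$ as $K$-modules. If $\cM\neq0$, this space has $K$-invariants for some $V$. So the modules $\Pi\otimes V$ are projective generators. Since $Q_c=(\Pi\otimes\C[\vG])^P$, they have the same morphisms as the modules $Q_c\otimes V$.
\end{proof}

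\subsection{Relevant orbits}
For each $P$-orbit on $\check\cB$ choose a point $b$. The stabilizer $P_b$ lies in a Borel subgroup, so its linear action on $\Sigma$ preserves a Lagrangian subspace. Let $\Sigma_b$ be the quotient of $\Sigma$ by such a subspace. Then $P_b$ acts on $\Sigma_b$ by affine transformations, and $\cW\cong D(\Sigma_b)$. The moment map sends an element of $\Lie P_b$ to its vector field plus a function.

Let $a\in\Sigma_b$ have stabilizer $J\subset P_b$. The classical moment map of $J$ is constant on the fiber of $\Sigma$ over $a$, and we denote its value by $\psi_a$. This is a character of $\Lie J$. It vanishes on the Lie algebra of any torus in $J$, because such a torus is conjugate into $K$ and has a fixed point in the fiber. A {\sl relevant orbit} is a pair $z=(Pb,P_ba)$ with $\psi_a=0$. We let $\vT_z$ be the image of $J$ in $\vT$, viewed as the quotient of the Borel subgroup $b$.

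The stack $\Lambda(\vM)/\vB$ is the quotient by $P$ of the zero level of the moment map on $T^*\check\cB\times\Sigma$. The fiber of this zero level over $(b,a)$ is empty unless $\psi_a=0$. In that case it is an affine bundle over an affine space, of dimension
\[
\operatorname{codim}Pb+\operatorname{codim}P_ba .
\]
Hence
\begin{equation}\label{pieces}
\Lambda(\vM)=\bigsqcup_z\Lambda_z,
\end{equation}
where $z$ runs over the relevant orbits. Each $\Lambda_z$ is a smooth irreducible Lagrangian, obtained from twisted conormal bundles, and it is an equivariant tower of affine bundles over $\vB/J$. We do not yet know that the union is finite.

An equivariant module on the orbit of $(b,a)$ amounts to a representation of $J$ on which $\Lie J$ acts by a prescribed character. Up to an overall sign, this character is $\psi_a+\lambda+\epsilon$. The term $\epsilon$ does not depend on $\lambda$. It is the sum of $\pm c$ and half-integral contributions from $\rho$ and from the weights on tangent and normal spaces. Such a representation can exist only if $\psi_a=0$. For a relevant orbit $z$, the irreducible ones are then the characters $\vartheta$ of $\vT_z$ with
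\begin{equation}\label{int}
d\vartheta=(\lambda+\epsilon)|_{\Lie\vT_z}.
\end{equation}

Let $S_z\subset T$ be the torus whose cocharacters are the characters of $\vT$ trivial on $\vT_z^\circ$. Equation \eqref{int} has a solution if and only if $\exp(2\pi i\lambda)$ lies in a certain coset $C_z$ of $S_z$, and then it has $|\pi_0(\vT_z)|$ solutions. We take $k_0$ to contain the values of $c$ on the cocharacters of $K$. Then the conditions on $\lambda$ given by \eqref{int} are defined over $k_0$.

\begin{proposition}\label{simple}
Let $\lambda$ be regular dominant and $e=\exp(2\pi i\lambda)$. The simple objects of $\cO_\lambda$ are parametrized by the pairs $(z,\vartheta)$ satisfying \eqref{int}. In particular their number is
\[
n(e):=\sum_{z:\ e\in C_z}|\pi_0(\vT_z)| .
\]
\end{proposition}

\begin{proof}
We use Lemma \ref{BB}. By Kashiwara's lemma and descent, the $P$-equivariant modules supported on $Pb$, on an open set in which this orbit is closed, are equivalent to the $P_b$-equivariant $D(\Sigma_b)$-modules. A pair $(z,\vartheta)$ gives a line bundle with connection on $P_ba$, whose minimal extension is a simple module of the latter kind. Extend the corresponding module to a coherent equivariant module supported on the closure of $Pb$. This has finite length by Proposition \ref{loc}, so it has a unique composition factor $L(z,\vartheta)$ which is nonzero on $Pb$.

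Restriction recovers $(z,\vartheta)$ from $L(z,\vartheta)$. Hence, again by Proposition \ref{loc}, only finitely many pairs satisfy \eqref{int} for the given $\lambda$.

Conversely, a nonzero coherent module has a nonzero fiber at a general point of its support, and this fiber is equivariant under the stabilizer. Apply this first on $\check\cB$ and then on $\Sigma_b$. We see that a general point of the support of a simple module lies in an orbit $Pb$ belonging to one of the finitely many pairs above. So the support has a dense orbit, and the module is determined by a simple $P_b$-equivariant $D(\Sigma_b)$-module. The same argument on $\Sigma_b$ shows that it is some $L(z,\vartheta)$.
\end{proof}

\section{Proof of the duality}\label{sec5}

\subsection{Integrality and connectedness}
We now compare the two descriptions of $\cO_\lambda$.

\begin{proposition}\label{key}
There are finitely many relevant orbits. For each of them, $C_z=S_z$ and $\vT_z$ is connected. For every subtorus $S\subset T$,
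\[
\#\{z:\ S_z=S\}=\#\{O:\ S_O=S\}.
\]
\end{proposition}

\begin{proof}
Every $e\in T$ is $\exp(2\pi i\lambda)$ for some regular dominant $\lambda$. By Propositions \ref{loc} and \ref{simple},
\begin{equation}\label{ineq}
n(e)\le m(e)\quad\text{for all }e\in T,
\end{equation}
with equality if $\lambda$ is $S$-generic. In the latter case $e\in C_z$ if and only if $S\subset C_z$, and this forces $C_z=S_z$. So for every subtorus $S$,
\[
\sum_{z:\ C_z=S_z\supset S}|\pi_0(\vT_z)|=\#\{O:\ S_O\supset S\}.
\]
By descending induction on $\dim S$ we get
\begin{equation}\label{count}
\sum_{z:\ C_z=S}|\pi_0(\vT_z)|=\#\{O:\ S_O=S\}.
\end{equation}
Thus, for every $e$, the orbits with $C_z=S_z$ already contribute $m(e)$ to $n(e)$. By \eqref{ineq} there are no other relevant orbits. In particular their number is finite.

It remains to show that $\vT_z$ is connected. Put $S=S_z$ and let $\mu\in X_*(S)$, so that $\mu$ is a character of $\vT$ trivial on $\vT_z^\circ$. We must show that $\mu$ is trivial on $\vT_z$. Enlarge $k_0$ so that the isomorphism of Lemma \ref{rigid} and all the relevant orbits are defined over $k_0$. Choose an $S$-generic $\lambda=\lambda_0+\eta$. Then $\lambda+\mu$ is also $S$-generic, and there is a field automorphism $\gamma$ of $\C$ over $k_0$ with $\gamma(\eta)=\eta+\mu$. Let $V$ be the irreducible representation with extreme weight $\mu$, and consider the composite
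\[
\Phi:\ \cO_\lambda\xrightarrow{\ \gamma\ }\cO_{\lambda+\mu}\xrightarrow{\ \pr_\lambda(V^*\otimes-)\ }\cO_\lambda .
\]

Since $\mu$ is orthogonal to the coroots of $L$, the vector $\mu+\lambda_0-w\lambda_0$ is longer than $\mu$ for $w\in W_L\smallsetminus\{1\}$, and so is not a weight of $V$. By Proposition \ref{tensor}, the second arrow preserves the labels of simple objects by orbits on $X^S$. The first arrow does so too, since the sheaves $\IC_O$ and the localization maps are defined with rational coefficients. Hence $\Phi$ fixes every simple object up to isomorphism.

Now use the labels $(z,\vartheta)$. The automorphism $\gamma$ preserves them, as they are defined over $k_0$. By the same comparison of lengths, the second arrow is the translation functor, given on $\check\cB$ by tensoring with the line bundle of weight $-\mu$. So $\Phi$ sends $L(z,\vartheta)$ to $L(z,\vartheta\mu^{-1})$. It follows that $\mu$ is trivial on $\vT_z$. The last assertion is now \eqref{count}.
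\end{proof}

\subsection{Characteristic cycles}
Let $\lambda\in X_*(T)$ be regular dominant. By \cite{BB1}, a simple object of $\cO_\lambda$ localizes to a $\vG$-equivariant $Q\otimes D_\lambda$-module. Choose a coherent equivariant lattice over the Rees algebra and reduce it modulo $\hbar$. The result is supported on $\vG\times^{\vB}\Lambda(\vM)\subset\vM\times T^*\check\cB$, and its cycle does not depend on the lattice. This defines
\[
\CC:\ K_0(\cO_\lambda)_\Q\to H(\vM).
\]

\begin{proof}[Proof of Theorem \ref{1.1}]
(i) By \eqref{pieces} and Proposition \ref{key}, the variety $\Lambda(\vM)$ is Lagrangian, and its components are the closures of the $\Lambda_z$. Each $z$ carries exactly one solution of \eqref{int}, and hence one simple object $L(z)$. By Theorem \ref{1.4}, the simple objects also correspond to the $B$-orbits on $X$. This gives the bijection.

We claim that $\CC$ is unitriangular with respect to it. Write $z'<z$ if the $P$-orbit of $z'$ lies in the boundary of that of $z$, or if these orbits agree and the same holds for the $P_b$-orbits. The grading group $\Gm$ normalizes $P$ and permutes the finitely many orbits $Pb$ underlying relevant orbits, so it preserves each of them. Choose the Lagrangian subspace defining $\Sigma_b$ to be invariant under the stabilizer of $b$ in $P\rtimes\Gm$, which embeds in the product of a Borel subgroup and $\Gm$. The quotient of this stabilizer by $P_b$ is connected, so it also preserves each of the finitely many relevant orbits in $\Sigma_b$.

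Consequently the Rees module of $L(z)$, with $\hbar$ inverted, is supported over the closure of $z$. Away from the boundary it is the direct image of a line bundle with connection, and has a lattice whose reduction is a line bundle on $\Lambda_z$. Therefore
\[
\CC(L(z))\in[\overline{\Lambda_z}]+\sum_{z'<z}\Z\,[\overline{\Lambda_{z'}}].
\]
In particular $\CC$ is an isomorphism. Our bijection is the only one for which the matrix of $\CC$ has no zero on the diagonal, so it does not depend on the choices in Section \ref{sec4}.

Combining $\CC$ with \eqref{pair}, we obtain an isomorphism
\[
\Psi:\ \cK(X)^*\xrightarrow{\ \sim\ }H(\vM).
\]
If $\lambda'-\lambda$ is dominant, then the translation functor $\cO_{\lambda'}\to\cO_\lambda$ respects \eqref{pair} by Proposition \ref{tensor}. It respects $\CC$ because it tensors with a line bundle. So $\Psi$ and the bijection are independent of $\lambda$.

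(ii) Fix a simple reflection $s$. An identity $1-w=u(1-s)$ with $w,u\in W$ forces $w=s$. So we may choose $\lambda$ such that $\lambda-w\lambda\in W(\lambda-s\lambda)$ only for $w=s$. Let $V$ be the virtual representation whose character is the sum of the $W$-orbit of $\lambda-s\lambda$. It is self-dual. By Proposition \ref{tensor}, the operator $\pr_\lambda(V\otimes-)$ acts on $K_0(\cO_\lambda)_\Q=\cK(X)^*$ as $s$.

On the other hand, tensoring a module with $V$ corresponds on $\check\cB$ to tensoring with the sum of the line bundles of its weights. By the choice of $\lambda$, only the weight $s\lambda-\lambda$ survives $\pr_\lambda$. Thus the same operator twists a $D_\lambda$-module into a $D_{s\lambda}$-module and takes derived global sections. By \cite{BB2} this is the intertwining functor, given by convolution with the standard $D$-module of the cell of $s$.

Taking associated graded modules turns this into convolution with the characteristic cycle of the kernel (\cite{KT}, \cite[\S\S3.4, 5.11]{CG}). The factor $Q$ plays no part here, since the convolution is proper and involves only $\check\cB$. The cycle of the kernel is the element $-s$ of $\Q[W]$. The sign reflects our normalization, in which $H(\mathrm{pt})$ is trivial, while the intertwining functor acts by $-1$ on the class of a finite dimensional representation. Hence
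\[
\Psi\circ s=-s\circ\Psi .
\]
Rational representations of a finite group are self-dual, so (ii) follows from \eqref{KH}.
\end{proof}

\subsection{Multiplicities over finite fields}

\begin{proof}[Proof of Theorem \ref{1.2}]
(i) The map $\Psi$ is defined intrinsically in terms of $(G,B,T,X)$ and $Q_\hbar$, so it commutes with $\sigma$. As $\cK(X)$ is a rational representation of $W\rtimes\langle\sigma\rangle$, we get
\[
\tr(w\sigma,\cK(X))=\sgn(w)\tr(w\sigma,H(\vM)).
\]
Now apply Proposition \ref{DL}.

(ii) The multiplicity of $\pi_E$ in $\C[X^F]$ is that of the corresponding simple module of the Hecke algebra in $\C[X^F]^{B^F}$. This space is the Hecke module of Section \ref{sec2} with parameter $q$. By Tits' deformation argument, the multiplicity equals that of $E$ in $\cK(X)$. Now apply Theorem \ref{1.1} (ii) and \eqref{KH}.

(iii) By Lang's theorem and Frobenius reciprocity, the multiplicity is the number of orbits $O$ such that $\theta$ is trivial on $S_O^F$. This condition says that $\theta\in\vT$ is killed by $X_*(S_O)$. By Proposition \ref{key}, the multiplicity is therefore the number of $z$ with $\theta\in\vT_z$.

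Recall that $\Lambda_z$ is a tower of affine bundles over $\vB/J$, where $J$ is now known to be connected. As in Lemma \ref{orb} (iii), the fixed locus $\Lambda_z^\theta$ is nonempty if and only if $\theta\in\vT_z$, and it is then irreducible. These loci are disjoint and Lagrangian in $\vM^\theta$. So their closures are the irreducible components of $\Lambda(\vM)^\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{1.3}]
By \eqref{KH} we have $H(\vM)\cong\cK(\check X)$. The two formulas follow from Theorem \ref{1.2}, together with Proposition \ref{DL} and Tits' deformation argument for $\check X$. In type $A$, every unipotent character of the split group is some $\pi_E$, and its Alvis-Curtis dual is $\pi_{E\otimes\sgn}$.
\end{proof}

\end{document}
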